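\documentclass[a4paper]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rigiditytheorem}[theorem]{Rigidity Theorem}

\def\proofend{\hbox to 1em{\hss}\hfill $\blacksquare$\bigskip}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\eps{\varepsilon}
\def\id{{\rm id}}
\def\lt{{\mathfrak t}}
\def\hM{\widehat M}
\def\Msec{{\cal M}_{sec\ge 0}}
\def\Rsec{{\cal R}_{sec\ge 0}}
\def\MRic{{\cal M}_{Ric>0}}

\begin{document}

\title{Nonconnected Moduli Spaces of Nonnegatively Curved\\ Metrics on Simply Connected Manifolds\\ in Every Dimension at Least Nine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
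We prove that every dimension $d\ge 9$ contains infinitely many homotopy types of closed simply connected manifolds whose moduli space of metrics of nonnegative sectional curvature has infinitely many connected components. Previous simply connected examples all have dimension $4k+3$. In dimensions six and eight we obtain disconnected moduli spaces. The metrics in our infinite families can be joined through metrics of positive Ricci curvature, so the index invariants used so far cannot separate them. We show instead that on many torus quotients of products of three-spheres a family of totally geodesic flat tori survives every deformation through nonnegative curvature.
\end{abstract}

\section{Introduction}\label{intro}

When a manifold $M$ carries metrics of nonnegative sectional curvature, one would like to know whether any two of them can be deformed into each other, up to isometry, without losing this property. In other words, one asks for the components of the moduli space $\Msec(M)$ of such metrics. The same question arises for positive scalar and positive Ricci curvature. We begin by recalling what is known for closed manifolds.

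Kreck and Stolz ([KS]) used their $s$-invariant to find simply connected seven-manifolds on which the moduli space $\MRic$ of Ricci positive metrics has infinitely many path components. Kapovitch, Petrunin and Tuschmann ([KPT]) noted that this is also true of $\Msec$ for these manifolds. Wraith ([Wr]) treated positive Ricci curvature on homotopy spheres of dimension $4k+3$. Dessai, Klaus and Tuschmann ([DKT]) then produced, in each dimension $4k+3\ge 7$, infinitely many homotopy types of closed simply connected manifolds for which $\Msec$ has infinitely many path components. More seven-dimensional examples, including the Milnor spheres, were found by Dessai ([De1]) and Goodman ([Go]).

Other dimensions have been reached with the help of the fundamental group. Examples with fundamental group $\Z/2$ are due to Dessai and Gonz\'alez-\'Alvaro ([DG]) and Goodman and Wermelinger ([GW]) in dimension five, and to Dessai ([De2]) in dimensions $4k+1\ge 9$. For infinite fundamental groups see Tuschmann and Wiemeler ([TW]).

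The results for finite fundamental group all rest on index theory for Dirac operators in positive scalar curvature. On a simply connected spin $d$-manifold the relative index of two such metrics lies in $KO_{d+1}$, which is finite unless $d\equiv 3 \bmod 4$. To our knowledge, no closed simply connected manifold of dimension $d\not\equiv 3\bmod 4$ was known to have even two components in $\Msec$. Our main result removes the congruence condition.

\begin{theorem}\label{main}
For every $d\ge 9$ there are closed smooth simply connected $d$-manifolds $M$, of infinitely many homotopy types, such that $\Msec(M)$ has infinitely many connected components. Moreover, infinitely many of these components are represented by Ricci positive metrics which lie in a single path component of $\MRic(M)$.
\end{theorem}

By the last assertion, these metrics cannot be told apart by any deformation invariant of positive scalar or Ricci curvature. In this respect the theorem is also new in dimensions $4k+3$.

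Together with the seven-dimensional examples, Theorem \ref{main} leaves only $d=4,5,6,8$ among the dimensions $d\ge 4$. We do not know whether infinitely many components occur on simply connected manifolds of these four dimensions. In two of them we prove a weaker statement.

\begin{theorem}\label{low}
In dimensions $6$ and $8$ there are closed smooth simply connected manifolds $M$, of infinitely many homotopy types, such that $\Msec(M)$ is disconnected.
\end{theorem}

Our manifolds are quotients of $(S^3)^n$ by free linear torus actions. Biquotients of this kind have been studied by Totaro ([To1], [To2]) and DeVito ([DV]), among others. With the submersion metric they are swept out by totally geodesic flat $n$-tori. We show that, under an arithmetic condition on the weights, the existence of such a family of flats is both open and closed among \emph{all} metrics of nonnegative curvature, with no symmetry assumed (Theorem \ref{rigidity}). The family determines the weights, so different presentations of one manifold give different components. The theorem applies already to $\C P^2\#\C P^2$: every metric in the component of its submersion metric has a plane of zero curvature at every point.

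The starting point is the classical fact that the first variation of curvature has mean zero on a totally geodesic flat torus (see [BDS], [St], [PW]). Bourguignon, Deschamps and Sentenac ([BDS]) showed that products without Killing fields have no analytic deformations to positive curvature. The closest precursor of our argument is a theorem of Burago and Qiu ([BQ]): a nonnegatively curved metric on $S^2\times S^2$ near a product without Killing fields is again a product. Like them, we turn the mean zero property into an $L^1$-estimate and interpolate. Their rigidity does not extend over a whole component. Indeed, building on the work of Brendle and Hung ([BH]), they also show that the round product is a limit of positively curved metrics. In our examples rigidity is caused by the pattern in which the flats intersect. This pattern does not depend on the metric, which is why a whole component can be controlled.

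As in [DKT], a result of Belegradek, Kwasik and Schultz ([BKS]) carries Theorem \ref{main} over to simply connected open manifolds, now in every dimension at least ten.

\begin{corollary}\label{open}
If $M$ is as in Theorem \ref{main}, then the moduli space of complete nonnegatively curved metrics on $M\times\R$ has infinitely many connected components.
\end{corollary}

Section \ref{prelim} introduces the manifolds, states the rigidity theorem and provides a regularity lemma. The rigidity theorem is proved in Section \ref{rigproof}, and the results above are deduced in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Spaces and moduli spaces of metrics}

For a closed manifold $M$ let $\Rsec(M)$ be the space of smooth metrics of nonnegative sectional curvature, with the $C^\infty$-topology. The moduli space $\Msec(M)$ is its quotient by ${\rm Diff}(M)$, and $\MRic(M)$ is defined in the same way. A ${\rm Diff}(M)$-invariant open and closed subset of $\Rsec(M)$ has open and closed image in $\Msec(M)$.

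We write $\|\cdot\|_s$ for $C^s$-norms with respect to fixed background data. Maps into $M$ are measured by means of a fixed embedding of $M$ in a Euclidean space.

\subsection{Torus quotients of products of three-spheres}\label{quotients}

Let $n\ge 2$. The letter $a$ will run through the $2n$ indices $(i,\pm)$, $1\le i\le n$. We call $(i,+)$ and $(i,-)$ \emph{opposite}.

\begin{definition}
A \emph{weight system} $c$ consists of $n$ pairs $(c_{i,+},c_{i,-})$ of vectors in $\Z^r$ such that every choice of one vector from each pair generates $\Z^r$. It is \emph{rigid} if
\begin{itemize}
\item[(R1)] $c_{i,+}$ and $c_{i,-}$ are linearly independent for each $i$, and
\item[(R2)] for $i\ne j$, neither of the vectors $c_{i,+}\pm c_{i,-}$ has the form $p\,c_{j,+}+q\,c_{j,-}$ with nonzero integers $p$ and $q$.
\end{itemize}
\end{definition}

Let $K=T^r$ act on $(S^3)^n\subset(\C^2)^n$, multiplying the coordinate $\zeta_a$ by the character $c_a$. This action is free, and $M=M_c:=(S^3)^n/K$ is a closed simply connected manifold of dimension $3n-r$. The product of the round metrics induces a metric $g_c$ of nonnegative curvature on $M$. The spectral sequence of $(S^3)^n\to M\to BK$ gives
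\begin{equation}\label{cohom}
H^2(M;\Z)=\Z^r,\qquad H^4(M;\Z)={\rm Sym}^2(\Z^r)/\langle c_{i,+}c_{i,-}\ :\ 1\le i\le n\rangle .
\end{equation}

The torus $T=T^{2n}/K$ acts on $M$. Its orbit map is $x:M\to Q:=[0,\pi/2]^n$, where $\sin x_i=|\zeta_{i,+}|$. The Lie algebra $\lt$ is spanned by the generators $e_a$ of the rotations of the coordinates $\zeta_a$. The submanifold $F_a=\{\zeta_a=0\}$ has codimension two and is Poincar\'e dual to $\pm c_a$.

The characters of $T$ are the vectors $\chi=(\chi_a)\in\Z^{2n}$ with $\sum\chi_ac_a=0$, where $\chi_a=\chi(e_a)$. The \emph{support} of $\chi$ is the set of $i$ with $(\chi_{i,+},\chi_{i,-})\ne 0$. In these terms rigidity reads as follows.
\begin{itemize}
\item[(R1)] The support of a nontrivial character has at least two elements.
\item[(R2)] If $\chi$ has support $\{i,j\}$ and $|\chi_{i,+}|=|\chi_{i,-}|=1$, then $\chi_{j,+}\chi_{j,-}=0$.
\end{itemize}

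Put $\hM=(\R/2\pi\Z)^n\times T$ and define
$$\Phi:\hM\to M,\qquad \Phi(x,\theta)=\theta\cdot[(\sin x_1,\cos x_1),\ldots,(\sin x_n,\cos x_n)].$$
We write $\partial_i=\partial/\partial x_i$, $X_i=d\Phi(\partial_i)$, and $Y_\xi$ for the action field of $\xi\in\lt$, so that $Y_\xi=d\Phi(\xi)$ along $\Phi$. The hypersurfaces $W_{i,+}=\{x_i=0\}$ and $W_{i,-}=\{x_i=\pi/2\}$ of $\hM$ are called \emph{walls}. Two walls meet unless they are opposite. Let $\rho_a$ be the involution of $\hM$ which reflects $x$ in $W_a$ and translates $\theta$ by $\pi e_a$. Then $\Phi\circ\rho_a=\Phi$, and the images of $Q\times T$ under the group generated by the $\rho_a$ cover $\hM$.

Each vertex of $Q$ gives a chart of $M$. We describe the one at $x=0$; the others arise by exchanging $(i,+)$ with $(i,-)$ and $x_i$ with $\pi/2-x_i$. Since $K$ acts freely, the circles generated by $e_{1,+},\ldots,e_{n,+}$ form an embedded torus $T^n\subset T$. Choose a splitting $T=T^n\times T'$ and write $\theta=(\theta_1,\ldots,\theta_n,\tau)$. Then $\{x_1,\ldots,x_n<\pi/2\}\subset M$ is identified with $\{(z,\tau)\in\C^n\times T':|z_i|<\pi/2\}$, and
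\begin{equation}\label{chart}
\Phi(x,\theta)=(x_1e^{\sqrt{-1}\theta_1},\ldots,x_ne^{\sqrt{-1}\theta_n},\tau).
\end{equation}
We fix a $T$-invariant partition of unity supported in the parts $\{|z_i|\le\pi/3\}$ of these \emph{vertex charts}. By (\ref{chart}), the Jacobian of $\Phi$ is a nowhere vanishing multiple of $\Delta:=\prod_i\sin 2x_i$.

\subsection{Adapted metrics}

For any metric $g$ on $M$ let $A=A(g)$ be the collection of vector fields
$$A_{ij}=\nabla_{\partial_i}X_j$$
along $\Phi$. We call $g$ \emph{adapted} if $A(g)=0$, that is, if all the maps $\Phi(\cdot,\theta)$ are totally geodesic. Their images are then immersed flat tori, and these cover $M$. An adapted metric need not be $T$-invariant. The metric $g_c$ is adapted, since the tori lift to horizontal products of great circles. Let
$${\cal U}_c=\{g\in\Rsec(M_c)\ :\ \varphi^*g\text{ is adapted for some }\varphi\in{\rm Diff}(M_c)\}.$$

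\begin{rigiditytheorem}\label{rigidity}
If $c$ is rigid, then ${\cal U}_c$ is open and closed in $\Rsec(M_c)$.
\end{rigiditytheorem}

For example, if $y_1,y_2$ is a basis of $\Z^2$, then the system $(y_1,y_2)$, $(y_1+y_2,y_1-y_2)$ is rigid. It describes $\C P^2\#\C P^2$ (cf. [To1]).

For an arbitrary metric $g$, the mean over $\hM$ of the matrix $g(X_i,X_j)$ is diagonal, by invariance under the $\rho_a$. Denote its diagonal entries by $\lambda_i>0$ and put
$$h_{ij}=g(X_i,X_j)-\lambda_i\delta_{ij},\qquad \omega_i(\xi)=g(X_i,Y_\xi).$$
The Koszul formula gives
\begin{align}
2g(A_{jk},X_i)&=\partial_jh_{ki}+\partial_kh_{ji}-\partial_ih_{jk},\label{K1}\\
2g(A_{jk},Y_\xi)&=\partial_j\omega_k(\xi)+\partial_k\omega_j(\xi)-\partial_\xi h_{jk}.\label{K2}
\end{align}

\begin{lemma}\label{homega}
One has $\|h\|_s+\|\omega\|_s\le C\|A\|_{s+2}$, where $C$ depends only on $s$ and a bound for $\|g\|_{s+2}$. In particular, $h=\omega=0$ if $g$ is adapted.
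\end{lemma}

\noindent
{\bf Proof:} Equation (\ref{K1}) bounds the $x$-derivatives of $h$. The average of (\ref{K2}) over $x$ bounds the $\theta$-derivatives of the $x$-average of $h$. As $h$ has mean zero, this bounds $h$. Now (\ref{K2}) bounds $\partial_j\omega_k+\partial_k\omega_j$, hence all second $x$-derivatives of $\omega$, and by periodicity the first ones. Finally, $\omega_j(e_a)$ vanishes on $W_a$, and the $e_a$ span $\lt$.\proofend

The next lemma recovers the weights from the flats. Let $\Lambda_i\subset\Z^r$ be the lattice generated by $c_{i,+}$ and $c_{i,-}$. Let $I(c)$ be the product, over all $i$, of the orders of the torsion subgroups of $\Z^r/\Lambda_i$.

\begin{lemma}\label{unique}
Let $c$ and $c'$ be weight systems, with $c'$ satisfying (R1). If $\varphi:M_c\to M_{c'}$ is a diffeomorphism and $\varphi^*g_{c'}$ is adapted, then $I(c)=I(c')$.
\end{lemma}

\noindent
{\bf Proof:} Comparing dimensions and second Betti numbers shows that both systems have the same $n$ and $r$. At a point of a principal orbit of $M_{c'}$, consider an $n$-dimensional subspace all of whose planes have zero curvature. By O'Neill's formula its horizontal lift projects with rank at most one to each factor $S^3$. So the lift is a sum of $n$ horizontal lines, one in each factor. By (R1), $K$ maps onto the torus $T^2$ acting on the $i$-th factor. Hence the $i$-th line is orthogonal to the $T^2$-orbit, and the subspace is spanned by $X_1,\ldots,X_n$.

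On a dense open set, therefore, $d\varphi$ matches the spans of the $X_i$. By Lemma \ref{homega} it also matches the tangent spaces of the orbits, which are their orthogonal complements. It follows that $\varphi$ and $\varphi^{-1}$ pull back the smooth functions $\sin^2x_i$ to invariant functions, so $\varphi$ maps orbits onto orbits.

The $F_a$ are the closures of the components of the union of the orbits of dimension $\dim T-1$, and two of them are disjoint exactly if they are opposite. Thus the isomorphism $\varphi^*$ of $H^2$ takes the pairs of $c'$ to those of $c$, up to order and signs.\proofend

\subsection{A regularity lemma}

Given a metric $g$ and a $C^2$-map $\varphi:M\to M$, put $A^\varphi_{ij}=\nabla_{\partial_i}\partial_j(\varphi\circ\Phi)$. For a diffeomorphism this is the image of $A_{ij}(\varphi^*g)$ under $d\varphi$.

\begin{lemma}\label{regular}
Let $k\ge 3$ and $\Lambda>0$, and let $g$ be a metric with $\|g\|_{k+3}\le\Lambda$ and $g\ge\Lambda^{-1}g_c$. There are $C,\eps_*>0$, depending only on $k$ and $\Lambda$, with the following property. If $|d\varphi(X_i)|\le\Lambda$ for all $i$ and $\|A^\varphi\|_0\le\eps$, where $0<\eps\le\eps_*$, then there is a smooth map $\varphi':M\to M$ with
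$$\|\varphi'\|_k\le C,\qquad \|\varphi'-\varphi\|_0\le C\eps,\qquad \|A^{\varphi'}\|_0\le C\eps^{1-2/k}.$$
In particular, if $A^\varphi=0$, then $\varphi$ is smooth and $\|\varphi\|_{k-1}\le C$.
\end{lemma}

\noindent
{\bf Proof:} By Gronwall's inequality, $\varphi\circ\Phi(\cdot,\theta)$ maps each straight segment of bounded length to a curve which is $C\eps$-close to the geodesic with the same initial velocity. By (\ref{chart}) this applies to the rays $t\mapsto(tz,\tau)$ of a vertex chart, so
$$|\varphi(z,\tau)-\exp_{\varphi(0,\tau)}(d\varphi_{(0,\tau)}z)|\le C\eps .$$
Thus, for fixed $\tau$, the map $\varphi$ is $C\eps$-close to a function of $z$ with bounded $C^{k+1}$-norm. Every $e_a$ rotates a $z$-coordinate in some vertex chart, and the principal orbits lie in all of these charts. Hence along every flow line of $Y_{e_a}$ in a principal orbit, $\varphi$ is also $C\eps$-close to a function with bounded $C^{k+1}$-norm. Both properties pass to the product $f$ of $\varphi$ with a member of the partition of unity. We regard $f$ as a compactly supported vector-valued function on $\C^n\times T'$.

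Choose smooth compactly supported kernels on $\R$ and on $\C^n$, the latter radial, with integral one and vanishing moments of orders $1,\ldots,k$. Let $S_N$ be the composition of the convolution in $z$ and the convolutions along the $2n$ flows of the $Y_{e_a}$, all at scale $1/N$. All these operators commute and are uniformly bounded on $C^0$. Taylor's formula, applied to one convolution at a time, gives the first of the estimates
$$\|S_Nf-f\|_0\le C(\eps+N^{-k-1}),\qquad \|S_NF\|_k\le CN^k\|F\|_0 .$$
The second holds for all $F$ and $N\ge1$, because the $e_a$ span $\lt$. From
$$S_{2N}f-S_Nf=S_{2N}(f-S_Nf)-S_N(f-S_{2N}f)$$
we get $\|S_{2N}f-S_Nf\|_k\le CN^k(\eps+N^{-k-1})$. Sum this over the powers of two up to a value $N$ comparable to $\eps^{-1/(k+1)}$. For this $N$ we obtain $\|S_Nf\|_k\le C$ and $\|S_Nf-f\|_0\le C\eps$, and $S_Nf$ is supported in the chart if $\eps_*$ is small. Adding over the charts and projecting to $M$ defines $\varphi'$.

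Along a straight unit segment, $\varphi'\circ\Phi(\cdot,\theta)$ differs from a geodesic by at most $C\eps$ in $C^0$ and by at most $C$ in $C^k$. By interpolation the difference is at most $C\eps^{1-2/k}$ in $C^2$, which bounds $A^{\varphi'}$. The last assertion follows by letting $\eps\to0$ for each $k$.\proofend

\section{Proof of the Rigidity Theorem}\label{rigproof}

\subsection{Closedness}

Let $g_m\to g$ in $\Rsec(M)$, and let $\varphi_m$ be diffeomorphisms such that $\tilde g_m=\varphi_m^*g_m$ is adapted. All bounds below are uniform in $m$.

By Lemma \ref{homega}, the function $t=\sqrt{\lambda_i}\,x_i$ has unit $\tilde g_m$-gradient $X_i/\sqrt{\lambda_i}$ away from $F_{i,\pm}$. So $t$ is the distance from $F_{i,+}$, and $L-t$ is the distance from $F_{i,-}$, where $L=\frac\pi2\sqrt{\lambda_i}$. The number $L$ is bounded above by the diameter. It is bounded below in terms of the injectivity radius, because the $x_i$-circles are closed geodesics of length $4L$. By Lemma \ref{regular}, a subsequence of the $\varphi_m$ converges smoothly to a map $\varphi$ with $A^\varphi=0$. Since $M$ is closed and simply connected, it remains to show that $\varphi$ is a local diffeomorphism.

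There is a smooth positive density on $M$ which pulls back to $|\Delta|\,dx\,d\theta$. Let $J_m$ be the volume density of $\tilde g_m$ relative to it. Consider an $x_i$-segment from $F_{i,+}$ to $F_{i,-}$ on which the other $x_j$ lie in $(0,\pi/2)$. Along it, $J_m\sin2x_i$ is proportional to the Jacobian ${\cal J}(t)$ of the normal exponential map of $F_{i,+}$ in polar coordinates.

All normal geodesics of $F_{i,+}$ are $x_i$-lines and have no focal point before time $L$. As the curvature is nonnegative, the principal curvatures of $F_{i,+}$ are bounded by $1/L$. The sectional curvature is bounded as well, so the Jacobi equation gives $t/2\le{\cal J}(t)\le2t$ on a uniform interval $[0,t_0]$. The same holds at the other end. On $[t_0,L-t_0]$ the Hessian of $t$ is bounded, by Hessian comparison for $t$ and $L-t$, and hence so is $(\log{\cal J})'$. Altogether $J_m$ varies by a bounded factor along the segment.

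By moving along such a segment to $F_a$ and back along another one, we can change $\theta$ by any multiple of $e_a$. So any two points of principal orbits are joined by a bounded number of pieces of such segments, and $\max J_m\le C\min J_m$. The volumes of the $\tilde g_m$ converge to that of $g$, hence $J_m\ge 1/C$. Thus $\varphi^*g$ is nondegenerate, and $g\in{\cal U}_c$.

\subsection{Improving an almost adapted metric}

Let ${\cal B}(\ell,\Lambda)$ be the set of $g\in\Rsec(M)$ with $\|g\|_{\ell+1}\le\Lambda$ and $g\ge\Lambda^{-1}g_c$. The following proposition is the main step.

\begin{proposition}\label{improve}
Let $c$ be rigid. There are $\ell\in\mathbb N$ and $\sigma>0$ such that for every $\Lambda$ and every $g\in{\cal B}(\ell,\Lambda)$ there is $\psi\in{\rm Diff}(M)$ with
$$\|\psi-\id\|_1\le C\|A(g)\|_\ell,\qquad \|A(\psi^*g)\|_0\le C\|A(g)\|_\ell^{1+\sigma},$$
where $C$ depends only on $\Lambda$.
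\end{proposition}

\noindent
{\bf Proof:} We shall not count derivatives. For a quantity $f$ constructed from $g$, we write $f=O(\eps^\mu)$ if for each $s$ there is an $\ell$ such that, for all $\Lambda$,
$$\|f\|_s\le C(s,\Lambda)\,\|A(g)\|_\ell^{\mu}\qquad\text{on }{\cal B}(\ell,\Lambda).$$
We call $f$ \emph{small} if $f=O(\eps)$, and \emph{negligible} if $f=O(\eps^\mu)$ for some $\mu>1$. The symbol $\equiv$ denotes equality up to a negligible term. In a vertex chart, norms are taken over $\{|z_i|\le\pi/3\}$. These orders are preserved by differentiation, integration and restriction, and they add under products. We need three more rules.
\begin{itemize}
\item[(a)] If $f$ is smooth and its product with $\Delta$, or with a real coordinate function, is $O(\eps^\mu)$, then so is $f$, by Hadamard's lemma. Since $\Delta\cdot(d\Phi)^{-1}$ is smooth, orders can be transferred in both directions through $\Phi$. In particular, a function or form on $M$ is $O(\eps^\mu)$ if its pull-back is, and a vector field along $\Phi$ is $O(\eps^\mu)$ if its inner products with the $X_i$ and $Y_\xi$ are.
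\item[(b)] A small quantity with negligible $L^1$-norm is negligible, because $\|f\|_s^2\le C\|f\|_{L^1}\|f\|_{s'}$ for large $s'$.
\item[(c)] If $\psi$ is the time-one flow of a small vector field $V$ on $M$, then $\psi-\id$ is small and $\psi^*g\equiv g+{\cal L}_Vg$.
\end{itemize}
By Lemma \ref{homega}, $h$ and $\omega$ are small. Steps 1--3 make $h$ negligible, and Steps 4--6 do the same for $\omega$.

\medskip\noindent
{\it Step 1: The tori are intrinsically almost flat.} For $p,q\in\R^n$ write $X_p=\sum p_iX_i$, and similarly for $\partial$, $h$ and $A$. The Gauss equation reads
$$R(X_p,X_q,X_q,X_p)=L_{pq}+|A_{pq}|^2-g(A_{pp},A_{qq}),$$
where
$$L_{pq}=\partial_p\partial_qh_{pq}-\tfrac12\partial_p^2h_{qq}-\tfrac12\partial_q^2h_{pp}.$$
The left side is nonnegative and $L_{pq}$ has mean zero. So the $L^1$-norm of $L_{pq}$ is $O(\eps^2)$, and $L_{pq}\equiv0$ by (b), uniformly for unit vectors $p,q$.

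Expand $h$ in a Fourier series in $x$, with coefficients $\hat h(\kappa,\theta)$. For $\kappa\ne0$, $p=\kappa/|\kappa|$ and $q\perp\kappa$, the $\kappa$-th coefficient of $L_{pq}$ is $\frac12|\kappa|^2\hat h_{qq}$. Hence the blocks of the $\hat h(\kappa,\theta)$ on $\kappa^\perp\times\kappa^\perp$ sum to a negligible tensor. The rest of $\hat h(\kappa,\theta)$ is uniquely of the form $\kappa\otimes y+y\otimes\kappa$. We obtain small functions $u_i$ on $\hM$ with
\begin{equation}\label{ueq}
h_{ij}+\partial_iu_j+\partial_ju_i\equiv b_{ij}(\theta),
\end{equation}
where $b$ is the $x$-average of $h$. By construction, $\sum u_i\,dx_i$ and $\sum b_{ij}\,dx_idx_j$ are invariant under the $\rho_a$. From (\ref{K1}) and (\ref{ueq}) we get
\begin{equation}\label{second}
\partial_j\partial_ku_i\equiv-\tfrac12(\partial_jh_{ki}+\partial_kh_{ji}-\partial_ih_{jk})=-g(A_{jk},X_i).
\end{equation}

\medskip\noindent
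{\it Step 2: Compatibility on the walls.} Say that a function has \emph{$a$-degree} $k$ if its Fourier series in $\theta$ involves only characters with $|\chi_a|=k$. Let $a=(i,\pm)$. On $W_a$, translation by $te_a$ changes neither $\Phi$ nor the $X_j$ with $j\ne i$, while $X_i$ depends linearly on $(\cos t,\sin t)$. Since $\nabla_{\partial_i}X_j=\nabla_{\partial_j}X_i$, it follows that on $W_a$, for $j,k\ne i$,
\begin{equation}\label{degrees}
h_{jk}\text{ has $a$-degree }0,\qquad h_{ij}\text{ and }\partial_ih_{jk}\text{ have $a$-degree }1 .
\end{equation}
We claim that $b\equiv0$ and that, after subtracting small functions of $\theta$ from the $u_j$, on each wall $W_a$ with $a=(i,\pm)$
\begin{equation}\label{compat}
u_j\ (j\ne i)\text{ has $a$-degree }0,\qquad u_i\text{ has $a$-degree }1,
\end{equation}
up to negligible terms.

Sort the characters into finitely many classes, according to whether each $|\chi_a|$ is $0$, $1$ or larger. The projection onto a class is a polynomial in commuting convolution operators along the circles, so it is bounded on every $C^s$. We may therefore project $h$, $u$ and $b$ to one class at a time.

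For the trivial character $b=0$, since $h$ has mean zero. Moreover $u_i$ is odd under the reflections in $W_{i,\pm}$, so it vanishes on these walls. This is the claim for this class.

Now fix a class of nontrivial characters $\chi$, with common support $S$. Call a function \emph{constant on a wall} if it is $\equiv$ a function of $\theta$ there. By periodicity, this holds as soon as its second $x$-derivatives along the wall are negligible. For $a=(i,\pm)$ and $j,k\ne i$, equations (\ref{ueq})--(\ref{degrees}) give the following.
\begin{itemize}
\item[(i)] If $\chi_a\ne0$, then $h_{jk}=0$ on $W_a$. Hence $u_j$ is constant on $W_a$, and $b_{jk}\equiv0$.
\item[(ii)] If $|\chi_a|\ne1$, then $h_{ij}=\partial_ih_{jk}=0$ on $W_a$. Hence $u_i$ is constant on $W_a$.
\end{itemize}
By (R1) and (i), all entries of $b$ are negligible, except possibly $b_{ij}$ when $S=\{i,j\}$. In that case suppose first that $\chi_a=0$ for one of the four indices $a=(i,\pm),(j,\pm)$. Then translation by $\pi e_a$ preserves $b_{ij}$. By $\rho_a$-invariance it also changes its sign, so $b_{ij}=0$. Otherwise (R2) provides both a wall $W_{i,\pm}$ and a wall $W_{j,\pm}$ to which (ii) applies. On their intersection $h_{ij}$, $\partial_ju_i$ and $\partial_iu_j$ are negligible, so $b_{ij}\equiv0$ by (\ref{ueq}).

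For fixed $j$, condition (\ref{compat}) requires $u_j\equiv0$ on the walls
$$W_{i,\pm}\ \text{ with }i\ne j,\ \chi_{i,\pm}\ne0,\qquad\text{and}\qquad W_{j,\pm}\ \text{ with }|\chi_{j,\pm}|\ne1 .$$
By (i) and (ii), $u_j$ is constant on each of them. Their union is connected unless they form exactly one pair of opposite walls. By (R1) such a pair would be $W_{i,\pm}$ with $i\ne j$. But then $S=\{i,j\}$, $|\chi_{j,+}|=|\chi_{j,-}|=1$ and $\chi_{i,+}\chi_{i,-}\ne0$, contrary to (R2). So $u_j$ is $\equiv$ one and the same small function of $\theta$ on all these walls. Subtracting it proves the claim, and does not affect (\ref{ueq}) or (\ref{second}).

\medskip\noindent
{\it Step 3: The first diffeomorphism.} We construct a small smooth one-form $\beta$ on $M$ with $\beta(X_i)\equiv u_i$ on $Q\times T$. By the partition of unity it suffices to do this in a vertex chart (\ref{chart}). There $X_i$ is the vector $e^{\sqrt{-1}\theta_i}$ in the $i$-th factor of $\C^n$.

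By (\ref{compat}), $u_i(0,\theta)$ is $\equiv$ a real linear form in $X_i$ with coefficients depending only on $\tau$. Let $j\ne i$. Differentiating (\ref{compat}) along the walls shows that, up to negligible terms, $\partial_ju_i(0,\theta)$ has degree $1$ in $\theta_i$ and degree $0$ in $\theta_k$ for $k\ne i,j$. It also has degree $1$ in $\theta_j$, because $\partial_ju_i\equiv-h_{ij}-\partial_iu_j$. So it is $\equiv$ a bilinear form in $X_j$ and $X_i$. Finally, $\partial_iu_i(0,\theta)\equiv-\frac12h_{ii}(0,\theta)$ is a quadratic form in the Euclidean unit vector $X_i$. Hence there are small linear and bilinear forms $\beta^0_\tau$, $\beta^1_\tau$ on $\C^n=\R^{2n}$ with
$$u_i(0,\theta)+\sum_jx_j\partial_ju_i(0,\theta)\equiv\beta^0_\tau(X_i)+\beta^1_\tau(z,X_i).$$
Let $\Gamma$ denote the Christoffel symbols of the first kind of $g$ in the chart, and put
$$\beta=\beta^0_\tau+\beta^1_\tau(z,\cdot)-\int_0^1(1-t)\,\Gamma_{(tz,\tau)}(z,z,\cdot)\,dt .$$
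This form is smooth. Since $\Gamma_{(tz,\tau)}(z,z,\cdot)=\sum x_jx_k\,g(A_{jk}(tx,\theta),\cdot)$, it is small by (a). Taylor's formula and (\ref{second}) give $\beta(X_i)\equiv u_i$.

The vector field $V$ dual to $\beta$ satisfies
$$({\cal L}_Vg)(X_i,X_j)=\partial_i\beta(X_j)+\partial_j\beta(X_i)-2\beta(A_{ij})\equiv-h_{ij}$$
on $Q\times T$, and by reflection on $\hM$. Replace $g$ by its pull-back under the time-one flow of $V$. We keep the constants $\lambda_i$, and orders still refer to the original metric. Now $h\equiv0$, and $\omega$ is still small.

\medskip\noindent
{\it Step 4: Representing $\omega$ by a form on $M$.} We construct a small smooth $\lt$-valued one-form $\alpha$ on $M$ such that $\alpha_i:=\alpha(X_i)$ satisfies
\begin{equation}\label{alpha}
\omega_i(\xi)\equiv g(Y_{\alpha_i},Y_\xi).
\end{equation}
Again it suffices to work in a vertex chart. Let $E_i=x_iX_i$ be the Euler field of the $i$-th factor, $f_i=\frac12\lambda_i|z_i|^2$, and $D_i=E_i-{\rm grad}\,f_i$. Then
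$$g(D_i,X_j)=x_ih_{ij},\qquad g(D_i,Y_\xi)=x_i\omega_i(\xi).$$
So the smooth field $D_i$ is small, and $df_j(D_i)=g(E_j-D_j,D_i)\equiv0$.

Write $z_j=(z',z'')\in\R^2$, and let $(P',P'')$ be the $j$-th component of $D_i$. We have just seen that $z'P'+z''P''\equiv0$. By (a), $P''\equiv0$ on $\{z'=0\}$. The small smooth function $\gamma_i^j=(P''-P''|_{z'=0})/z'$ therefore satisfies $P''\equiv z'\gamma_i^j$ and, by (a) again, $P'\equiv-z''\gamma_i^j$. Including the $T'$-components of $D_i$, we obtain a small smooth $\lt$-valued function $\gamma_i$ with $D_i\equiv Y_{\gamma_i}$.

On $\{z_i=0\}$ the field $D_i$ vanishes, hence so do all components of $\gamma_i$ other than $\gamma_i^i$. For $j=i$ we have $(P',P'')=(1-\lambda_iG)z_i$, where $G$ is a diagonal $2\times2$ block of the symmetric matrix $g^{-1}$. So $\partial P'/\partial z''=\partial P''/\partial z'$ on $\{z_i=0\}$, which gives $\gamma_i^i\equiv0$ there. By Hadamard's lemma there is thus a small smooth form $\alpha$ with $\alpha(E_i)\equiv\gamma_i$ for all $i$. Dividing by $x_i$ yields (\ref{alpha}).

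\medskip\noindent
{\it Step 5: The form $\alpha$ is almost closed along the tori.} This is an approximate version of O'Neill's formula. Regard $\lt$-valued functions as vector fields on $\hM$. Put $\nu_i=\partial_i-\alpha_i$, $N_i=d\Phi(\nu_i)$ and $B_{ij}=\nabla_{\nu_i}N_j$. Then
\begin{equation}\label{frame}
g(N_i,N_j)\equiv\lambda_i\delta_{ij},\qquad g(N_i,Y_\xi)\equiv0 .
\end{equation}
The brackets $[\nu_i,\nu_j]$ and $[\nu_i,\xi]$ are small and $\lt$-valued. Fix $i\ne j$, and put $\Omega=[\nu_i,\nu_j]$ and $Z=d\Phi(\Omega)$. The Koszul formula, (\ref{frame}) and (a) show that all $g(B_{kl},N_m)$ are negligible, and that
$$B_{ii}\equiv B_{jj}\equiv0,\qquad B_{ij}\equiv-B_{ji}\equiv\tfrac12Z,\qquad g(\nabla_\xi N_j,N_i)\equiv\tfrac12g(Z,Y_\xi).$$
Consequently, for some $\mu>2$,
\begin{align*}
0\le R(N_i,N_j,N_j,N_i)&=\nu_i\,g(B_{jj},N_i)-\nu_j\,g(B_{ij},N_i)\\
&\qquad-g(B_{jj},B_{ii})+g(B_{ij},B_{ji})-g(\nabla_\Omega N_j,N_i)\\
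&=\partial_i\,g(B_{jj},N_i)-\partial_j\,g(B_{ij},N_i)-\tfrac34|Z|^2+O(\eps^\mu),
\end{align*}
since every discarded term is a product of a small and a negligible factor. Integrating over $\hM$ shows that the $L^2$-norm of $Z$ is negligible. By (b) and (a), $Z\equiv0$ and $\Omega\equiv0$. Therefore $\partial_i\alpha_j\equiv\partial_j\alpha_i$.

\medskip\noindent
{\it Step 6: The second diffeomorphism.} By Step 5, radial integration in the cube gives a small function $v:Q\times T\to\lt$ with $\partial_jv\equiv\alpha_j$. Since $\alpha$ is a form on $M$, the function $\alpha_j$ has $a$-degree $0$ on $W_a$ whenever $a=(i,\pm)$ and $j\ne i$. So the part of $v$ in a class of nontrivial characters is constant on each face $W_a\cap(Q\times T)$ with $\chi_a\ne0$. By (R1) the union of these faces is connected. After subtracting a small function of $\theta$, we may thus assume that for every $a$ the function $v$ has $a$-degree $0$ on $W_a\cap(Q\times T)$, up to a negligible term.

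In a vertex chart we then have $v(0,\theta)\equiv v_0(\tau)$ for a small function $v_0$, and
$$v\equiv v_0(\tau)+\int_0^1\alpha_{(tz,\tau)}(z)\,dt .$$
The right side is small and smooth on the chart. By the partition of unity we may therefore take $v$ to be a small smooth function on $M$, with $\partial_j(v\circ\Phi)\equiv\alpha_j$.

The vector field $-Y_v$ on $M$ lifts to the field $-v$ on $\hM$, whose flow preserves the $x_i$. Put $\hat g=\Phi^*g$. As $\hat g(\partial_i,\cdot)-\lambda_i\,dx_i$ is small,
$$({\cal L}_{-v}\hat g)(\partial_i,\cdot)={\cal L}_{-v}\big(\hat g(\partial_i,\cdot)\big)-\hat g(\partial_iv,\cdot)\equiv-\hat g(\alpha_i,\cdot).$$
Pulling back by the time-one flow of $-Y_v$ therefore changes $\hat g(\partial_i,\cdot)$ into a form which is $\equiv\hat g(\nu_i,\cdot)\equiv\lambda_i\,dx_i$, by (\ref{frame}). So both $h$ and $\omega$ have become negligible. By (\ref{K1}), (\ref{K2}) and (a), so has $A$. The composition $\psi$ of the two diffeomorphisms has the required properties.\proofend

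\subsection{Openness}

We iterate Proposition \ref{improve} in the manner of Nash and Moser, using Lemma \ref{regular} to restore the lost derivatives. Let $g_0\in\Rsec(M)$ be adapted. Choose $k\ge\ell+3$ so large that $\vartheta:=1-(\ell+2)/k$ satisfies $\vartheta>1/2$ and $(1+\sigma)\vartheta>1+\sigma/2$.

Let $\eps_0>0$ be small and put $\eps_{m+1}=\eps_m^{1+\sigma/2}$. Let $g\in\Rsec(M)$ lie in a fixed small $C^{k+3}$-neighbourhood of $g_0$ and satisfy $\|A(g)\|_0\le\eps_0$. These conditions hold in a neighbourhood of $g_0$. The constants below do not depend on $g$, $m$ or $\eps_0$. Starting with $\varphi_0=\id$, we construct smooth maps $\varphi_m$ with
\begin{equation}\label{induction}
\|\varphi_m-\id\|_1\le1,\qquad \|\varphi_m-\id\|_0\le\sum_{j<m}\eps_j^{1/2},\qquad \|A^{\varphi_m}\|_0\le\eps_m .
\end{equation}

Given $\varphi_m$, Lemma \ref{regular} yields $\varphi_m'$ with $\|\varphi'_m\|_k\le C$ and $\|\varphi'_m-\varphi_m\|_0\le C\eps_m$. By interpolation, $\|\varphi'_m-\id\|_1$ tends to zero with $\eps_0$, uniformly in $m$. So $\varphi'_m$ is a diffeomorphism, and $g'_m=(\varphi'_m)^*g$ lies in ${\cal B}(\ell,\Lambda)$ for a fixed $\Lambda$. Interpolating between $\|A(g'_m)\|_0\le C\eps_m^{1-2/k}$ and $\|A(g'_m)\|_{k-2}\le C$ gives $\|A(g'_m)\|_\ell\le C\eps_m^\vartheta$.

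Apply Proposition \ref{improve} to $g'_m$ to obtain $\psi_m$, and put $\varphi_{m+1}=\varphi'_m\circ\psi_m$. Then
$$\|\varphi_{m+1}-\varphi'_m\|_1\le C\eps_m^\vartheta,\qquad \|A^{\varphi_{m+1}}\|_0\le C\eps_m^{(1+\sigma)\vartheta}.$$
If $\eps_0$ is small enough, this gives (\ref{induction}) for $m+1$.

The $\varphi'_m$ converge uniformly and are bounded in $C^k$. So they converge in $C^2$ to a map $\varphi$ with $A^\varphi=0$. This map is $C^1$-close to the identity, and it is smooth by Lemma \ref{regular}. Hence $g\in{\cal U}_c$. As ${\cal U}_c$ is invariant under diffeomorphisms, it is open. This completes the proof of Theorem \ref{rigidity}.\proofend

\section{Proofs of Theorems \ref{main} and \ref{low} and Corollary \ref{open}}\label{proofs}

Theorem \ref{rigidity} and Lemma \ref{unique} immediately give the following criterion.

\begin{proposition}\label{criterion}
Let $c$ be rigid, let $c'$ satisfy (R1), and suppose that $M_{c'}$ is diffeomorphic to $M_c$. If $I(c)\ne I(c')$, then $g_c$ and $g_{c'}$ represent different connected components of $\Msec(M_c)$.\proofend
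\end{proposition}

We now describe the weight systems for Theorem \ref{main}. Write $d\ge9$ as $d=7+2k+3l$ with $k,l\ge0$ and $k+l\ge1$. Put $n=3+k+l$ and $r=2+k$, and let $p_1,\ldots,p_n\ge5$ be distinct primes. Denote a basis of $\Z^r$ by $y_1$, $y_2$ and $y_i$, $4\le i\le 3+k$. Let $c$ consist of the pairs
\begin{equation}\label{weights}
\begin{gathered}
p_1(y_1,\ y_2),\qquad p_2(y_1+y_2,\ y_1-y_2),\qquad p_3(y_1+2y_2,\ 2y_1+y_2),\\
(y_i,\ y_i+p_iy_1)\quad(4\le i\le3+k),\qquad p_i(y_1,\ y_2)\quad(3+k<i\le n).
\end{gathered}
\end{equation}

\begin{lemma}\label{examples}
\begin{enumerate}
\item The pairs (\ref{weights}) form a rigid weight system, and $\dim M_c=d$.
\item The first three pairs define a seven-manifold $N$ with $H^4(N;\Q)=0$.
\item The order of the torsion subgroup of $H^4(M_c;\Z)$ is divisible by $p_3$.
\end{enumerate}
\end{lemma}

\noindent
{\bf Proof:} Choose one vector from each of the first three pairs. Up to sign, their three determinants are $p_1p_2$, one of $p_1p_3$, $2p_1p_3$, and one of $p_2p_3$, $3p_2p_3$. These have no common divisor, so the vectors generate $\Z^2=\langle y_1,y_2\rangle$. Hence the first three pairs form a weight system in $\Z^2$, and $c$ is one in $\Z^r$. Moreover $3n-r=d$.

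Condition (R1) is clear. For (R2), note that $\Lambda_j\cap\Z^2\subset p_j\Z^2$. Each vector $c_{i,+}\pm c_{i,-}$ either involves a basis vector occurring in no other pair, or is $p_i$, $2p_i$ or $3p_i$ times a primitive vector of $\Z^2$. So it lies in no $\Lambda_j$ with $j\ne i$.

The quadrics $y_1y_2$, $y_1^2-y_2^2$ and $2y_1^2+5y_1y_2+2y_2^2$ are linearly independent, so (\ref{cohom}) gives the second assertion. In $H^4(M_c;\Z)$ the relations with $4\le i\le 3+k$ merely eliminate $y_i^2$. Hence the torsion subgroup is the finite quotient of ${\rm Sym}^2(\Z^2)$ by the remaining relations. Modulo $p_3$ these lie in the span of $y_1y_2$ and $y_1^2-y_2^2$, which gives the third assertion.\proofend

Omitting the last pair of $c$ gives a manifold $B=P/K'$, where $P=(S^3)^{n-1}$, and $B$ fibres over $N$. We have $M_c=P\times_{K'}F$, where $F$ is a round $S^3$ if $l>0$ and the round sphere $S^2=S^3/S^1$ if $l=0$. Let $L_1,L_2$ be the line bundles over $N$ associated with the characters $y_1,y_2$. Then $M_c\to B$ is the sphere bundle of the pull-back of
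$$E(p_n)=L_1^{p_n}\oplus L_2^{p_n}\quad(l>0),\qquad\text{respectively}\qquad E(p_n)=L_1^{p_n}\oplus\R\quad(l=0).$$

\begin{lemma}\label{ricci}
Let $c$ and $c'$ be as in (\ref{weights}), with the same $p_1,\ldots,p_{n-1}$, and suppose that $E(p_n)\cong E(p_n')$ as real vector bundles. Then $M_c$ and $M_{c'}$ are diffeomorphic, and $g_c$ and $g_{c'}$ lie in the same path component of $\MRic(M_c)$.
\end{lemma}

\noindent
{\bf Proof:} The first assertion is clear. Let $g_t$ be the submersion metric on $M_c$ obtained by giving the last sphere radius $t\in(0,1]$. The subgroup of $K$ fixing given points in $n-1$ of the spheres acts freely on the remaining one, so it has dimension at most one. Hence the horizontal space projects with rank at least two to each sphere. Every nonzero horizontal vector therefore lies in a horizontal plane of positive curvature, and $g_t$ has positive Ricci curvature by O'Neill's formula.

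The projection $(M_c,g_t)\to B$ is a Riemannian submersion, and $B$ has positive Ricci curvature by the same argument. Its horizontal distribution comes from the principal connection on $P$. The dual metric on the fibres is $t^{-2}g_F^{-1}+q$, where $q\ge0$ is a smooth tensor independent of $t$. Define $g_{t,s}$ by replacing $q$ with $sq$, $0\le s\le1$.

In orthonormal frames for $g_{t,s}$, the integrability tensor and its horizontal derivatives are $O(t)$ as $t\to0$. The second fundamental form of the fibres is $O(t^2)$, and its first derivatives are $O(t)$. By [Be, 9.36] the vertical, horizontal and mixed parts of the Ricci tensor are
$$t^{-2}{\rm Ric}_F+O(1),\qquad {\rm Ric}_B+O(t),\qquad O(t),$$
uniformly in $s$. So for small $t$ we can join $g_c$ to the connection metric $g_{t,0}$ through metrics of positive Ricci curvature, and likewise for $c'$. Identify the two Euclidean vector bundles and join the two connections by a segment. For small $t$ the same estimates apply to the connection metrics along this segment.\proofend

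\noindent
{\bf Proof of Theorem \ref{main}:} Fix $p_1,\ldots,p_{n-1}$. The homotopy groups of the simply connected spaces $BSO(3)$ and $BSO(4)$ are finite except in degree four, and $H^4(N;\Z)$ is finite. By obstruction theory, $N$ carries only finitely many oriented vector bundles of rank three or four. So there is an infinite set of primes $p_n$ for which the bundles $E(p_n)$ are isomorphic.

By Lemma \ref{ricci}, the corresponding $M_c$ are all diffeomorphic to one manifold $M$, and the metrics $g_c$ lie in one path component of $\MRic(M)$. The number $I(c)$ is a fixed multiple of $p_n^2$ if $l>0$, and of $p_n$ if $l=0$. By Lemma \ref{examples} and Proposition \ref{criterion}, the metrics $g_c$ lie in pairwise different connected components of $\Msec(M)$.

Finally let $p_3$ tend to infinity. By Lemma \ref{examples} the order of the torsion of $H^4(M;\Z)$ is unbounded, so infinitely many homotopy types occur.\proofend

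\noindent
{\bf Proof of Theorem \ref{low}:} Let $p\equiv1\bmod4$ be a prime, and let $y_1,\ldots,y_r$ be a basis of $\Z^r$, where $r=3$ or $4$. Let $c$ consist of the first $r$ of the pairs
$$(y_1,\ y_2),\qquad(y_1+y_2,\ y_1-y_2),\qquad(y_3,\ y_3+py_1),\qquad(y_4,\ y_4+3y_1).$$
This is a weight system satisfying (R1), and $\dim M_c=2r$. The vectors $c_{i,+}\pm c_{i,-}$ which lie in some $\Lambda_j$ with $j\ne i$ are $y_1\pm y_2\in\Lambda_2$ and $2y_1,2y_2,-py_1,-3y_1\in\Lambda_1$. Each of them is a multiple of a single member of the $j$-th pair, so $c$ is rigid.

Write $p^2=u^2+v^2$ with $u,v$ coprime, $u$ odd and $v$ even. Let $c'$ be obtained from $c$ by replacing $py_1$ with $uy_1+vy_2$. Then $c'$ satisfies (R1), and $I(c)=p\,I(c')$.

The first two pairs define $\C P^2\#\C P^2$, where $y_1y_2=0$ and $y_1^2=y_2^2$. Both $M_c$ and $M_{c'}$ are fibre products of linear $S^2$-bundles over it, one for each further pair. For both systems the third pair gives a bundle with $w_2=y_1\bmod 2$ and first Pontrjagin class $p^2y_1^2$. Over a closed simply connected four-manifold these two classes determine an $SO(3)$-bundle ([DW]). So $M_c$ and $M_{c'}$ are diffeomorphic, and $\Msec(M_c)$ is disconnected by Proposition \ref{criterion}.

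To distinguish homotopy types, take coefficients in $\Z/q$ for a prime $q\ge5$. With $t_3=2y_3+py_1$ and $t_4=2y_4+3y_1$, the remaining relations become $t_3^2=p^2y_1^2$ and $t_4^2=9y_1^2$. If $q\ne p$, a class in $H^2$ with square zero therefore has the form $\alpha y_1+\beta y_2$ with $\alpha^2+\beta^2=0$, so there are at most two lines of such classes. If $q=p$, there are at least three, spanned by $y_1\pm\sqrt{-1}\,y_2$ and $t_3$. Thus different primes $p$ give different homotopy types.\proofend

\noindent
{\bf Proof of Corollary \ref{open}:} We argue as in [DKT]. By [BKS, Prop.~2.8], passing to the soul gives a homeomorphism from the moduli space of complete nonnegatively curved metrics on $M\times\R$, with the topology of smooth convergence on compact sets, to the disjoint union of the spaces $\Msec(S)$. Here $S$ runs through the diffeomorphism types of souls of such metrics. One of these types is $M$, so the assertion follows from Theorem \ref{main}.\proofend

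\subsubsection*{\large References}

\begin{description}
\small
\item{[BDS]} J.-P. Bourguignon, A. Deschamps, P. Sentenac, {\it Conjecture de H. Hopf sur les produits de vari\'et\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 5} (1972), 277--302.
\item{[Be]} A. Besse, {\it Einstein manifolds}, Springer, Berlin 1987.
\item{[BH]} S. Brendle, P. K. Hung, {\it A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.
\item{[BKS]} I. Belegradek, S. Kwasik, R. Schultz, {\it Moduli spaces of nonnegative sectional curvature and non-unique souls}, J. Diff. Geom. {\bf 89} (2011), 49--86.
\item{[BQ]} D. Burago, H. Qiu, {\it Rigidity and positive curvature near product metrics on $S^2\times S^2$}, arXiv:2612.00394.
\item{[De1]} A. Dessai, {\it On the moduli space of nonnegatively curved metrics on Milnor spheres}, arXiv:1712.08821.
\item{[De2]} A. Dessai, {\it Moduli space of nonnegatively curved metrics on manifolds of dimension $4k+1$}, arXiv:2005.04741.
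\item{[DG]} A. Dessai, D. Gonz\'alez-\'Alvaro, {\it Moduli space of metrics of nonnegative sectional or positive Ricci curvature on homotopy real projective spaces}, Trans. Amer. Math. Soc. {\bf 374} (2021), 1--33.
\item{[DKT]} A. Dessai, S. Klaus, W. Tuschmann, {\it Nonconnected moduli spaces of nonnegative sectional curvature metrics on simply connected manifolds}, Bull. London Math. Soc. {\bf 50} (2018), 96--107.
\item{[DV]} J. DeVito, {\it The classification of compact simply connected biquotients in dimension 6 and 7}, arXiv:1403.6087.
\item{[DW]} A. Dold, H. Whitney, {\it Classification of oriented sphere bundles over a $4$-complex}, Ann. of Math. (2) {\bf 69} (1959), 667--677.
\item{[Go]} M. J. Goodman, {\it On the moduli spaces of metrics with nonnegative sectional curvature}, Ann. Global Anal. Geom. {\bf 57} (2020), 305--320.
\item{[GW]} M. J. Goodman, J. Wermelinger, {\it The moduli space of nonnegatively curved metrics on quotients of $S^2\times S^3$ by involutions}, arXiv:2204.01189.
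\item{[KPT]} V. Kapovitch, A. Petrunin, W. Tuschmann, {\it Non-negative pinching, moduli spaces and bundles with infinitely many souls}, J. Diff. Geom. {\bf 71} (2005), 365--383.
\item{[KS]} M. Kreck, S. Stolz, {\it Nonconnected moduli spaces of positive sectional curvature metrics}, J. Amer. Math. Soc. {\bf 6} (1993), 825--850.
\item{[PW]} P. Petersen, F. Wilhelm, {\it Some principles for deforming nonnegative curvature}, arXiv:0908.3026.
\item{[St]} M. Strake, {\it Curvature increasing metric variations}, Math. Ann. {\bf 276} (1987), 633--641.
\item{[To1]} B. Totaro, {\it Cheeger manifolds and the classification of biquotients}, J. Diff. Geom. {\bf 61} (2002), 397--451.
\item{[To2]} B. Totaro, {\it Curvature, diameter, and quotient manifolds}, Math. Res. Lett. {\bf 10} (2003), 191--203.
\item{[TW]} W. Tuschmann, M. Wiemeler, {\it On the topology of moduli spaces of non-negatively curved Riemannian metrics}, arXiv:1712.07052.
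\item{[Wr]} D. J. Wraith, {\it On the moduli space of positive Ricci curvature metrics on homotopy spheres}, Geom. Topol. {\bf 15} (2011), 1983--2015.
\end{description}

\end{document}
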